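\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\io}{\int_\Omega}
\newcommand{\de}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\proofof}[1]{\medskip\noindent{\bf Proof of #1.}~~}
\newcommand{\step}[1]{\smallskip\noindent{\sl #1}~}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Nonconvergent solutions of Cahn-Hilliard equations\\
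with smooth potential and arbitrary mobility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the scalar Cahn-Hilliard equation in three space dimensions, with or without viscosity and with a nondegenerate mobility. Convergence of solutions to a single equilibrium is known for the usual analytic potentials. We prove that it can fail, for an open set of initial data, when the potential is of class $C^\infty$. The domain is convex and close to a ball. The potential is obtained from the quartic or the logarithmic one by a modification which is supported near the origin and arbitrarily small in $C^3$. One such potential works for every mobility and every viscosity: all finite energy solutions starting from a suitable open set have a whole arc of equilibria as their $\omega$-limit set. The same construction gives a bounded nonconvergent solution of the Neumann problem for $u_t=\Delta u+f(u)$ with $f\in C^\infty(\RR)$. In the examples of Pol\'a\v cik, Rybakowski and Simondon, the nonlinearity depends also on the space variable.
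\end{abstract}

\noindent{\bf AMS (MOS) subject classification:}~~35K55, 35B40, 35K57, 37L15.

\section{Introduction}

This paper is concerned with the long time behavior of single trajectories of the equation
\begin{equation}\label{CH}
 u_t-\dive\big(b(u)\nabla w\big)=0,\qquad w=\eps u_t-\Delta u+W'(u),
\end{equation}
in a smooth bounded domain $\Omega\subset\RR^3$, with homogeneous Neumann conditions for $u$ and $w$. Here $\eps\ge0$ is the viscosity, and the mobility $b$ is Lipschitz continuous and lies between two positive constants. The standard choices for the double well potential $W$ are
\begin{equation}\label{standard}
 \frac14(r^2-1)^2\qquad\text{and}\qquad
 (1+r)\log(1+r)+(1-r)\log(1-r)-\frac{\lambda+2}2r^2,\quad\lambda>0.
\end{equation}

Weak solutions were constructed by Barrett and Blowey \cite{BB}. Schimperna \cite{S} proved that they satisfy the energy equality, and obtained global attractors for a wide class of $C^2$ potentials. Because of the energy equality, a solution can accumulate only at equilibria. The basic question is then whether it selects one of them.

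For analytic potentials, positive answers were given by Rybka and Hoffmann \cite{RH} and by Abels and Wilke \cite{AW} when $b$ is constant. Nonconstant mobilities have been treated recently, in two dimensions by Conti, Galimberti, Gatti and Giorgini \cite{CGGG} and in three by Grasselli and Poiatti \cite{GP}. All these proofs use the \L ojasiewicz-Simon inequality \cite{Si}, and they leave open whether analyticity is really needed.

The same question has a long history for the semilinear heat equation
\begin{equation}\label{heatin}
 u_t=\Delta u+f(u)
\end{equation}
in a bounded domain. Without any analyticity, bounded solutions converge in one dimension \cite{Ze,Ma}, when they are positive solutions of the Dirichlet problem in a ball \cite{HP}, and when the linearizations at the limit points have kernels of dimension at most one \cite{HR}. On the other hand, a smooth gradient flow in the plane may spiral towards a circle of equilibria \cite{PdM}. Pol\'a\v cik and Rybakowski \cite{PR}, and then Pol\'a\v cik and Simondon \cite{PS}, reproduced this behavior on a center manifold of an equation with $f=f(x,u)$. Complicated dynamics also occur for $f=f(u,\nabla u)$ \cite{DP}, where there is no gradient structure, and nonconvergence has been found in a nonlocal gradient flow without diffusion \cite{PP}. As far as we know, the case $f=f(u)$ has remained open, and so has the case of \eqref{CH}, even for constant $b$. We refer to \cite{Po2} for a survey.

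Here we show that convergence fails for both equations. We find a convex domain, and a small smooth modification of either potential in \eqref{standard}, such that for {\sl every}\/ mobility and {\sl every}\/ $\eps\ge0$ equation \eqref{CH} has an {\sl open}\/ set of initial data whose solutions move back and forth forever along an arc of equilibria. The same potential gives a nonconvergent solution of the Neumann problem for \eqref{heatin}. As in \cite{PR}, the starting point is a multiple eigenvalue of the linearized problem. The rest of the construction is different, and has to overcome three obstacles.
\begin{enumerate}
\item[(i)] A function $f(x,u)$ offers enough freedom to prescribe the dynamics on a center manifold, but a function of one variable does not. We take $W''=-\lambda$ on an interval, where $\lambda$ is a triple eigenvalue of $-\Delta$. The eigenfunctions whose range is exactly this interval form a curve of equilibria, with parameter $\theta$. If an eigenfunction exceeds the two endpoints by $\rho_+$ and $\rho_-$, its energy is approximately
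\[
 a_+(\theta)\Phi_+(\rho_+)+a_-(\theta)\Phi_-(\rho_-),
\]
where $\Phi_\pm$ can be chosen freely. We choose two staircases with infinitely many steps. The variable $\rho_\pm$ that stands on the higher step drives $\theta$, and the two variables drive it in opposite directions.
\item[(ii)] Each of $\rho_\pm$ must wait on its step until $\theta$ has covered a fixed distance, whatever metric is induced by $b$ and $\eps$. For this we use that the extrema of the eigenfunctions lie on a curved boundary. Curvature adds to the energy a fractional integral of order $1/2$ of $\Phi_\pm$, with a coefficient depending on $\theta$. This term tilts the steps, so strongly that the metric becomes irrelevant, and the tilt changes sign when $\theta$ crosses a threshold. We get the required monotonicity of the coefficients by perturbing a ball.
\item[(iii)] The solutions in \cite{S} are weak ones, and no uniqueness is available for them there. We therefore derive the finite dimensional dynamics directly from the energy equality, without invariant manifolds.
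\end{enumerate}

Section~\ref{secmain} contains the assumptions, the main theorem, the construction of the potential and the statements of the auxiliary results. These are proved in Section~\ref{secproofs}. Equation \eqref{heatin} is treated in Section~\ref{secheat}.

\section{Notations and main results}\label{secmain}

We set $H:=L^2(\Omega)$, with scalar product $(\cdot,\cdot)$ and norm $\|\cdot\|$, and $V:=H^1(\Omega)$. A subscript $0$ marks the subspaces of elements with zero mean, and $\Pi$ is the orthogonal projection of $H$ onto $H_0$. We assume
\begin{equation}\label{hpb}
 b\in W^{1,\infty}(\RR),\qquad\inf b>0.
\end{equation}
The operators $B,B_u:V\to V'$ are given by $\langle Bv,z\rangle=\io\nabla v\cdot\nabla z$ and $\langle B_uv,z\rangle=\io b(u)\nabla v\cdot\nabla z$. The inverse of $B_u:V_0\to V_0'$ is denoted by $\cN_u$.

We fix a reference potential $W_0$ such that
\begin{equation}\label{hpW}
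 W_0\in C^\infty(I)\text{ is even},\qquad W_0''(r)\ge W_0''(0)=:-\lambda\quad\forall\,r\in I,\qquad\lambda>0,
\end{equation}
and one of the following holds:
\begin{equation}\label{hpW2}
 I=\RR,\ \ \lim_{r\to\infty}W_0(r)/r^2=+\infty,\qquad\text{or}\qquad
 I=(-1,1),\ \ \lim_{r\to1}W_0'(r)=+\infty.
\end{equation}
Both potentials in \eqref{standard} are admissible. Let $W\in C^\infty(I)$ satisfy $W'(0)=0$ and agree with $W_0$ outside a compact subset of $I$. The energy and the phase space are
\[
 \cE(v):=\io\Big(\frac{|\nabla v|^2}2+W(v)\Big),\qquad
 \cV_0:=\{v\in V_0:\ W(v)\in L^1(\Omega)\},
\]
and $\cV_0$ carries the distance $\|v-z\|_V+\|W(v)-W(z)\|_{L^1(\Omega)}$.

\begin{definition}
An\/ {\rm energy solution} with datum $u_0\in\cV_0$ is a function $u$ such that $u(0)=u_0$ and, for all $T>0$,
\begin{gather*}
 u\in H^1(0,T;V')\cap L^\infty(0,T;V)\cap L^2(0,T;H^2(\Omega)),\qquad \eps u_t,\,W'(u)\in L^2(0,T;H),\\
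 w:=\eps u_t+Bu+W'(u)\in L^2(0,T;V),\qquad u_t+B_uw=0\ \text{ a.e.\ in }(0,T).
\end{gather*}
\end{definition}

We shall use the following facts from \cite[Thm.~2.3 and Lemma~2.4]{S}. Every $u_0\in\cV_0$ is the datum of at least one energy solution. Every energy solution takes its values in $\cV_0$, its energy is absolutely continuous in time, and
\begin{equation}\label{energy}
 \frac{d}{dt}\cE(u)=-D,\qquad D:=\io b(u)|\nabla w|^2+\eps\|u_t\|^2.
\end{equation}
Our main result reads as follows.

\begin{theorem}\label{main}
Let\/ \eqref{hpW}--\eqref{hpW2} hold. There is a smooth, bounded, strictly convex domain $\Omega\subset\RR^3$, which can be taken arbitrarily close to a ball, with the following property. For every $\delta>0$ there exist $W\in C^\infty(I)$ with
\begin{equation}\label{close}
 W=W_0\ \text{ outside }(-\delta,\delta),\qquad\|W-W_0\|_{C^3}\le\delta,
\end{equation}
and a smooth compact arc\/ $\Gamma\subset\cV_0$ of equilibria, not reduced to a point, such that the following holds. For every $\eps\ge0$ and every $b$ satisfying\/ \eqref{hpb} there is a nonempty open set $\cO\subset\cV_0$ such that every energy solution with datum in $\cO$ satisfies
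\[
 \lim_{t\to\infty}\operatorname{dist}_{\cV_0}(u(t),\Gamma)=0,\qquad\omega(u)=\Gamma,
\]
where $\omega(u)$ is the set of its limit points as $t\to\infty$. In particular, none of these solutions converges, not even in the sense of distributions.
\end{theorem}

\begin{remark}
The objects $\Omega$, $W$ and $\Gamma$ are chosen before $b$ and $\eps$. The classical equation, with $b\equiv1$ and $\eps=0$, is included. The domain is special, since its first positive Neumann eigenvalue is triple, and we make no claim about general domains.
\end{remark}

We now describe the construction. Let $X$ be an eigenspace of $B$ with eigenvalue $\lambda$. We call $v\in X$ {\sl regular}\/ if it attains its maximum $h(v)$ over $\overline\Omega$ at a single point, this point lies on $\de\Omega$, and the Hessian of $v$ is negative definite there. At that point, let $-A$ be the Hessian of $v|_{\de\Omega}$, let $A_0:=\lambda h(v)-\tr A$, and let $\kappa$ be the shape operator of $\de\Omega$, with $\kappa=\mathrm{Id}$ for the unit ball. We put
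\begin{equation}\label{abeta}
 a(v):=\frac{(2\pi)^{3/2}}{2\sqrt{A_0\det A}},\qquad
 \beta(v):=\frac23\sqrt{\frac2{\pi A_0}}\,\Big(\frac{\tr(\kappa A)}{A_0}-2\tr\kappa\Big).
\end{equation}
For functions on $\RR$ which vanish on $(-\infty,0]$ we use the convolution $*$ and the half integral
\[
 Jg(r):=\frac1{\sqrt\pi}\int_0^r\frac{g(r-\sigma)}{\sqrt\sigma}\,d\sigma .
\]
Recall that $J^2g(r)=\int_0^rg$, and that $J$ commutes with differentiation on smooth functions of this kind.

\begin{lemma}\label{lemabel}
The regular elements form an open subset of $X$, on which $h$, $a$ and $\beta$ are smooth. Locally in this set, for small $\rho\ge0$ and all $\Sigma\in C^\infty(\RR)$ vanishing on $(-\infty,0]$,
\begin{equation}\label{abel}
 \io(J\Sigma'')\big(v-h(v)+\rho\big)
 =a(v)\big[\Sigma+\beta(v)J\Sigma+R(v,\cdot)*\Sigma\big](\rho),
\end{equation}
where the kernel $R$ is independent of $\Sigma$ and is bounded together with its derivatives in $v$.
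\end{lemma}

We write $h_\pm(v):=h(\pm v)$, and define $a_\pm$ and $\beta_\pm$ in the same way.

\begin{lemma}\label{lemdomain}
There are smooth strictly convex domains, arbitrarily close to a ball, with the following properties. The first positive eigenvalue of $B$ is $\lambda$, and its eigenspace $X$ has dimension three. There exist $v_*,\psi\in X$ such that $\pm v_*$ are regular and, at $v_*$, the differentials $dh_+$ and $dh_-$ are linearly independent and
\begin{equation}\label{signs}
 dh_\pm\,\psi=0,\qquad da_+\psi<0<d\beta_+\psi,\qquad d\beta_-\psi<0<da_-\psi.
\end{equation}
\end{lemma}

From now on $\Omega$ is one of these domains, and $P$ is the orthogonal projection onto $X$.

\medskip\noindent{\bf The potential.}~~Take a small $r_0>0$, and an odd nondecreasing $\chi\in C^\infty(\RR)$ which vanishes on $[-1,1]$ and satisfies $\chi(r)=r$ for $|r|\ge2$. Set $g_0(r):=W_0'(r)+\lambda r$, and define $\Psi$ by $\Psi(0)=0$ and $\Psi'(r)=g_0(r_0\chi(r/r_0))$. Then $\Psi$ is even and convex, and vanishes on $[-r_0,r_0]$. Our potential is
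\begin{equation}\label{defW}
 W(r):=\Psi(r)-\frac\lambda2r^2+\phi(r)+c_W,
\end{equation}
where $\phi\in C_c^\infty(-r_0,r_0)$ is defined below and the constant $c_W$ is such that $W=W_0$ for $|r|\ge2r_0$. Since $g_0(r)=O(r^3)$, we have $\|W-W_0\|_{C^3}\le Cr_0+\|\phi\|_{C^3}$.

By homogeneity we can assume $\|v_*\|_{L^\infty}\le r_0/4$. Let
\[
 c_\pm:=h_\pm(v_*),\qquad\rho_\pm(v):=h_\pm(v)-c_\pm,\qquad\theta(v):=M(v-v_*,\psi).
\]
If $M$ is large and $\rho_0$ is small, then $(\rho_+,\rho_-,\theta)$ are coordinates on a neighbourhood $\cU=\{|\rho_\pm|\le\rho_0,\ |\theta|\le2\}$ of $v_*$ in $X$. We may also assume that, on $\cU$, formula \eqref{abel} holds for $\pm v$ and $\rho\le\rho_0$, and
\begin{equation}\label{signs2}
 \|v\|_{L^\infty}\le r_0/2,\qquad\pm\de_\theta a_\pm\le-c<0,\qquad\pm\de_\theta\beta_\pm\ge c>0.
\end{equation}
The arc in Theorem~\ref{main} will be $\Gamma:=\{\rho_+=\rho_-=0,\ |\theta|\le1\}$.

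Let $S\in C^\infty(\RR)$ vanish on $(-\infty,0]$, be convex on $(-\infty,1/2]$, and satisfy $S(1-r)=1-S(r)$. Then $S'\ge\min\{S,1-S\}$. For a small $\nu\in(0,1]$ and $n\ge2$, we set
\[
 s_n:=2^{-n},\qquad E_n:=\frac\nu{n!},\qquad\theta_n:=1-\frac1n,\qquad
 S_n(r):=S\Big(\frac{r-s_n}{s_n^4}\Big).
\]
We put $\beta_n:=\beta_+(0,0,\theta_n)$ if $n$ is even, and $\beta_n:=\beta_-(0,0,-\theta_n)$ if $n$ is odd. In the next formula $n$ runs over the even integers for the sign $+$, and over the odd ones for the sign $-$:
\[
 \Phi_\pm:=\sum_nE_nS_n,\qquad k_\pm:=J\Phi_\pm',\qquad
 \gamma_\pm:=\lim_n\beta_n-\sum_n(\beta_{n+2}-\beta_n)S_n.
\]
Thus, on the step $[s_n+s_n^4,s_{n-2}]$, the corresponding function $\Phi_\pm$ is constant and $\gamma_\pm=\beta_n$. Finally, we take $\zeta_0\in C_c^\infty(-r_0,r_0)$ equal to $1$ on $[-r_0/2,r_0/2]$, and define
\begin{equation}\label{defphi}
\begin{gathered}
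 \Sigma_\pm(r):=\int_0^r(\Phi_\pm'-\gamma_\pm k_\pm),\qquad\phi_\pm:=J\Sigma_\pm'',\\
 \phi(r):=\zeta_0(r)\big[\phi_+(r-c_+)+\phi_-(-r-c_-)\big].
\end{gathered}
\end{equation}
The function $\phi$ is proportional to $\nu$ and vanishes on $[-c_-,c_+]$. In particular, every $v\in\Gamma$ solves $Bv+W'(v)=0$. For $v\in X$ we set
\[
 F(v):=\io\phi(v),\qquad m(v):=\max_{1\le j\le3}\|\phi^{(j)}(v)\|_{L^\infty(\Omega)}.
\]

\begin{lemma}\label{lemF}
The function $\phi$ is of class $C^\infty$. For all large $n$,
\begin{equation}\label{flat}
 v\in\cU,\ \ \rho_\pm(v)\le8s_n\quad\Longrightarrow\quad m(v)\le E_n^{4/5}.
\end{equation}
Moreover, on $\cU\cap\{\rho_\pm\ge0\}$, with $\Phi_\pm$, $k_\pm$ and $\gamma_\pm$ evaluated at $\rho_\pm$,
\begin{gather}
 F=\sum_\pm\Phi_\pm\big(a_\pm+O(\sqrt{\rho_\pm})\big),\qquad
 \de_\theta F=\sum_\pm\Phi_\pm\big(\de_\theta a_\pm+O(\sqrt{\rho_\pm})\big),\label{F0}\\
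 \de_{\rho_\pm}F=a_\pm\big[\Phi_\pm'+(\beta_\pm-\gamma_\pm)k_\pm\big]+O(\Phi_++\Phi_-).\label{F1}
\end{gather}
\end{lemma}

\noindent{\bf The stages of the motion.}~~During the $n$-th stage we write $s:=s_n$ and use the coordinates
\[
 (x,y,\vartheta):=(\rho_+,\rho_-,\theta)\ \text{ if $n$ is even},\qquad
 (x,y,\vartheta):=(\rho_-,\rho_+,-\theta)\ \text{ if $n$ is odd}.
\]
The stage takes place in a box $\cB_n$. It begins in an initial set $\cI_n$ and ends on a landing set $\cL_n$. These are
\begin{align*}
 \cB_n&:=\big\{x\ge s/2,\ \ y\ge s,\ \ S_{n-2}(x)\le1/2,\ \ S_{n-1}(y)\le1/2,\\
 &\hspace{5cm}-\theta_{n-1}-n^{-3}\le\vartheta\le\theta_n+n^{-3}\big\},\\
 \cI_n&:=\big\{x\ge4s-s^{9/8},\ \ y\ge2s-s^{9/8},\ \ S_{n-2}(x)\le s,\ \ S_{n-1}(y)\le s,\\
 &\hspace{5cm}|\vartheta+\theta_{n-1}|\le s^{1/8}\big\},\\
 \cL_n&:=\cB_n\cap\big\{S_n(x)\le s/2,\ \ S_{n-1}(y)\le s/2\big\}.
\end{align*}
For large $n$ we have $0<\rho_\pm\le5s$ and $|\theta|\le1$ on $\cB_n$, and $\cI_n$ lies in the interior of $\cB_n$. The next lemma is the core of the argument.

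\begin{lemma}\label{lemstage}
Given $K\ge1$, the following holds for all large $n$. Let $z:[0,T]\to\cB_n$ be absolutely continuous, with $z(0)\in\cI_n$ and $z(t)\notin\cL_n$ for $t<T$. Assume that, for a.e.\ $t$,
\begin{equation}\label{descent}
 \|z'+G(t)\nabla F(z)\|\le E_n^{5/4},
\end{equation}
where $G(t)$ is a symmetric operator on $X$ with $K^{-1}\le G(t)\le K$. Then $z(T)$ is an interior point of $\cB_n$, and $T\le C(K)/E_n$. If $z(T)\in\cL_n$, then $z(T)\in\cI_{n+1}$.
\end{lemma}

It remains to connect \eqref{descent} with the partial differential equation. For $u\in\cV_0$ we write $v:=Pu$, $q:=u-v$, and
\[
 Q(u):=\frac12\big(\|\nabla q\|^2-\lambda\|q\|^2\big)+\io\Psi(u)
 =\cE(u)-\io\phi(u)-c_W|\Omega|.
\]
The functional $Q$ is continuous on $\cV_0$. Since $\lambda$ is the first positive eigenvalue, $Q(u)\ge c\|q\|_V^2$.

\begin{lemma}\label{lemred}
Given $b$ and $\eps$, there are positive constants $c_0,C,K,Z_0$ with the following property. With every energy solution one can associate locally absolutely continuous functions $Z:[0,\infty)\to\RR$ and $z:[0,\infty)\to X$, with $Z\ge Q(u)$ and $Z(0)=Q(u_0)$, such that
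\begin{gather}
 Z'+c_0Z\le Cm(v)^2,\qquad\|z-v\|\le CZ^{1/2},\label{red1}\\
 \|z'+G(t)\nabla F(z)\|\le C\big(Z+m(v)^2\big)\label{red2}
\end{gather}
on every interval $[0,T]$ on which $v\in\cU$ and $Z\le Z_0$. Here $G(t)$ is symmetric and $K^{-1}\le G(t)\le K$.
\end{lemma}

\section{Proofs}\label{secproofs}

The letters $c$ and $C$ denote positive constants, which may change from line to line and never depend on $n$, on time, or on the solution.

\proofof{Lemma~\ref{lemabel}}
Near the maximum point we use coordinates $(x',x_3)$, where $x_3\ge0$ is the distance from $\de\Omega$ and $x'$ are geodesic normal coordinates on $\de\Omega$ centered at that point. The Neumann condition reads $\de_3v(x',0)=0$. Hence a critical point of $v|_{\de\Omega}$ is a critical point of $v$, and by the equation $-\Delta v=\lambda v$ the Hessian at the origin is $-\operatorname{diag}(A,A_0)$. As $v$ is strictly concave in these coordinates near the origin, the implicit function theorem gives the first assertion.

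In polar coordinates $(r,\omega)$ of the half space we have $h-v=r^2K_0(v,r,\omega)$, with $K_0$ smooth and positive. Taking $r\sqrt{K_0}$ as a new radial variable, we see that the distribution of $h-v$ has, near $\sigma=0$, a density $\sqrt\sigma K_1(v,\sqrt\sigma)$ with $K_1$ smooth and positive. We write this density as
\begin{equation}\label{density}
 \tilde a(v)\Big[\frac{2\sqrt\sigma}{\sqrt\pi}+\tilde\beta(v)\sigma+\sigma^{3/2}K_2(v,\sqrt\sigma)\Big],
\end{equation}
with $K_2$ smooth. The left hand side of \eqref{abel} is the convolution of \eqref{density} with $J\Sigma''$. The functions $2\sqrt{\sigma/\pi}$ and $\sigma$ are the kernels of $J^3$ and $J^4$. Moreover, $J(\sigma^{3/2}K_2)=\sigma^2K_3(v,\sqrt\sigma)$ with $K_3$ smooth. Two integrations by parts give \eqref{abel}, with $\tilde a,\tilde\beta$ in place of $a,\beta$ and with $R:=\de_\sigma^2\big(\sigma^2K_3(v,\sqrt\sigma)\big)$. This kernel is a smooth function of $(v,\sqrt\sigma)$.

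To identify the coefficients, note that \eqref{density} implies
\[
 \io e^{\tau(v-h)}=\tilde a\,\tau^{-3/2}\big(1+\tilde\beta\,\tau^{-1/2}+O(\tau^{-1})\big)
 \qquad\text{as }\tau\to\infty.
\]
We compute the same integral by Laplace's method. The leading Gaussian integral gives $\tilde a=a$. The volume element is $1-x_3\tr\kappa+O(|x|^2)$. The cubic Taylor terms of $v$ are odd in $x'$, except for $\de_3^3v\,x_3^3/6$, since no term is linear in $x_3$. For the half Gaussian weight $e^{-\tau A_0x_3^2/2}$, the mean of $x_3$ is $\sqrt{2/(\pi\tau A_0)}$, and the mean of $x_3^3$ is $2/(\tau A_0)$ times this number. Therefore
\[
 \tilde\beta=\sqrt{\frac2{\pi A_0}}\,\Big(\frac{\de_3^3v}{3A_0}-\tr\kappa\Big).
\]
The surface at distance $x_3$ from $\de\Omega$ has the metric $|(\mathrm{Id}-x_3\kappa)dx'|^2$. Differentiating $-\Delta v=\lambda v$ in $x_3$ at the origin, we thus get $\de_3^3v=2\tr(\kappa A)-A_0\tr\kappa$. Hence $\tilde\beta=\beta$.\qed

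\proofof{Lemma~\ref{lemdomain}}
Apart from the value of the eigenvalue, the required properties are invariant under dilations. So it is enough to work near the unit ball. Its first positive Neumann eigenvalue is $\lambda_0=4.33\ldots$, with eigenfunctions $j(r)\,\xi\cdot\omega$, where $\xi\in\RR^3$ and $\omega\in\mathbb S^2$. The function $j$ is increasing, and we normalize it by $j(1)=1$. Then $j'(1)=0$ and
\[
 \mu:=-j''(1)=\lambda_0-2>1.
\]
All nonzero eigenfunctions are regular. For $|\xi|=1$ we have $h=1$, $A=\kappa=\mathrm{Id}$ and $A_0=\mu$.

\step{Keeping the multiplicity.}
We use standard boundary perturbation theory \cite{He} and a transversality argument as in \cite{CdV}. Let $g$ be a finite sum of spherical harmonics of odd degree, to be chosen later, and let $p$ be a spherical harmonic of degree two. Consider the domain $\{r<1+\eta g+p\}$, with $\eta$ and $p$ small. Its three eigenvalues near $\lambda_0$ are those of a symmetric matrix which depends smoothly on $(\eta,p)$. By Hadamard's formula, the derivative of this matrix at $(0,0)$, in the direction of a boundary displacement $f$, is a nonzero multiple of the quadratic form
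\[
 \xi\mapsto\int_{\mathbb S^2}f(\omega)\big(|\xi|^2-(1+\lambda_0)(\xi\cdot\omega)^2\big)\,d\omega.
\]
This form vanishes for odd $f$, and it depends bijectively on $f$ from the harmonics of degree two to the traceless forms. By the implicit function theorem there is a smooth function $p(\eta)=O(\eta^2)$ for which the eigenvalue remains triple. The eigenvalue then equals $\lambda_0+O(\eta^2)$.

The eigenfunctions $v_\xi$ depend linearly on $\xi$ and smoothly on $\eta$. Their derivative $v_1$ with respect to $\eta$ at $\eta=0$ solves
\begin{equation}\label{shape}
 \Delta v_1+\lambda_0v_1=0\ \text{ for }r<1,\qquad
 \de_rv_1=\mu g\,\xi\cdot\omega+\nabla_Sg\cdot\nabla_S(\xi\cdot\omega)\ \text{ for }r=1,
\end{equation}
where the subscript $S$ refers to the sphere. After a linear change of the parameter $\xi$, depending on $\eta$, we can assume that $v_1$ is the unique even solution of \eqref{shape}.

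\step{First variations.}
Let $|\xi|=1$. In the variable $\omega$, the boundary trace of $v_\xi$ is $\xi\cdot\omega+\eta v_1(\omega)+O(\eta^2)$. The metric of the boundary is $1+2\eta g+O(\eta^2)$ times the round one, and the maximum point is $\xi+O(\eta)$. Up to errors which are $O(\eta^2)$ in $C^1(\mathbb S^2)$, we find
\[
 h=1+\eta f_1(\xi),\qquad\frac{\tr A}h=2+\eta f_2(\xi),\qquad\tr\kappa=2+\eta f_3(\xi),
\]
where
\[
 f_1(\xi)=v_1(\xi),\qquad f_2(\xi)=-(\Delta_S+2)v_1(\xi)-4g(\xi),\qquad f_3=-(\Delta_S+2)g.
\]
To the same order, $A_0/h=\mu-\eta f_2$, $\det(A/h)=1+\eta f_2$ and $\tr(\kappa A)/h=2+\eta(f_2+f_3)$. By \eqref{abeta}, the following two functions, which are homogeneous of degree zero in $\xi$, have the expansions
\begin{equation}\label{expand}
 ah^{3/2}=\bar a+\eta\,l_1f_2+O(\eta^2),\qquad
 \beta h^{1/2}=\bar\beta+\eta\,(l_2f_2+l_3f_3)+O(\eta^2).
\end{equation}
Here $\bar a,\bar\beta,l_1,l_2,l_3$ are constants. The constant $l_1$ is a nonzero multiple of $1-1/\mu$, and $l_3$ is a nonzero multiple of $2-1/\mu$. So neither of them vanishes.

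The maps $g\mapsto f_i$ are linear and commute with rotations. Hence they multiply the harmonics of odd degree $\ell$ by numbers $m_i(\ell)$, and the $f_i$ are odd. To compute these numbers we take $g=P_\ell(t)$, where $t=\xi\cdot\omega$ and $P_\ell$ is the Legendre polynomial. The recurrence relations for $tP_\ell$ and $(1-t^2)P_\ell'$ show that the boundary datum in \eqref{shape} equals
\[
 \frac{(\ell+1)(\mu-\ell)P_{\ell+1}+\ell(\mu+\ell+1)P_{\ell-1}}{2\ell+1}.
\]
The Dirichlet-to-Neumann map of $\Delta+\lambda_0$ multiplies $P_k$ by $d_k=k+O(1/k)$, as one sees from the power series of the Bessel functions. Hence $v_1=(p_\ell P_{\ell+1}+q_\ell P_{\ell-1})/(2\ell+1)$ on the sphere, with
\[
 p_\ell=\frac{(\ell+1)(\mu-\ell)}{d_{\ell+1}}=\mu-\ell+O(\ell^{-1}),\qquad
 q_\ell=\frac{\ell(\mu+\ell+1)}{d_{\ell-1}}=\mu+\ell+2+O(\ell^{-1}).
\]
It follows that, as $\ell\to\infty$,
\begin{gather*}
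 m_1(\ell)=\frac{p_\ell+q_\ell}{2\ell+1}\sim\frac{\mu+1}\ell,\qquad m_3(\ell)=\ell^2+\ell-2,\\
 m_2(\ell)=\frac{p_\ell(\ell^2+3\ell)+q_\ell(\ell^2-\ell-2)}{2\ell+1}-4\sim(\mu-1)\ell.
\end{gather*}

\step{Choice of $g$.}
These three sequences have different orders of growth, so they are linearly independent. Thus there are three odd degrees $\ell_j$ for which the matrix $(m_i(\ell_j))$ is invertible. At a given point $\xi_*\in\mathbb S^2$, the gradient of a harmonic of degree $\ell_j$ can be prescribed freely. Consequently we can prescribe the three vectors $\nabla_Sf_i(\xi_*)$. We fix a unit tangent vector $\tau$ at $\xi_*$ and choose $g$ so that, at $\xi_*$,
\[
 \nabla_Sf_1\ne0,\qquad\de_\tau f_1=0,\qquad
 l_1\de_\tau f_2<0<\de_\tau(l_2f_2+l_3f_3).
\]
Let $v_*:=v_{\xi_*}$. As $\eta\searrow0$, the gradients at $\xi_*$ of $(h_++h_-)/2$ and of $(h_+-h_-)/(2\eta)$ tend to $\xi_*$ and to $f_1\xi_*+\nabla_Sf_1$, respectively. Hence $dh_+$ and $dh_-$ are independent for small $\eta>0$, and their common kernel is spanned by a vector $\psi$ which tends to $\tau$. Since $dh_\pm\psi=0$, the numbers $da_\pm\psi$ and $d\beta_\pm\psi$ have the same signs as the derivatives of $a_\pm h_\pm^{3/2}$ and $\beta_\pm h_\pm^{1/2}$ along $\psi$. Now \eqref{signs} follows from \eqref{expand}, because $f_2$ and $f_3$ are odd.\qed

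\proofof{Lemma~\ref{lemF}}
Consider the smooth functions $f$ which vanish on $(-\infty,0]$ and satisfy, for each $j$ and some constant $C_j$,
\[
 \sup_{r\le s_n}|f^{(j)}(r)|\le C_j^n/n!\qquad\forall\,n\ge1.
\]
Since $|S_n^{(j)}|\le C(j)\,2^{4jn}$, the functions $\Phi_\pm$ belong to this class. The class is stable under differentiation and under $J$. It is also stable under multiplication by $\gamma_\pm$, because the $j$-th derivative of $\gamma_\pm$ on $[s_{n+1},s_n]$ is at most $C(j)\,2^{4jn}$. Hence $\phi_\pm$ belong to the class. This proves the smoothness of $\phi$ and \eqref{flat}.

By \eqref{abel}, $F$ is the sum over the two signs of
\[
 a_\pm(v)\big[\Sigma_\pm+\beta_\pm(v)J\Sigma_\pm+R(\pm v,\cdot)*\Sigma_\pm\big](\rho_\pm).
\]
Let us drop the sign. We have $\Phi'\ge0$, $k\ge0$, $Jk=\Phi$ and $\int_0^\rho k=J\Phi\le C\sqrt\rho\,\Phi$, and $\gamma$ is bounded. Therefore
\begin{gather*}
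 |\Sigma-\Phi|+|J\Sigma|+|R*\Sigma|+|\nabla_vR*\Sigma|\le C\sqrt\rho\,\Phi,\\
 \Sigma'=\Phi'-\gamma k,\qquad J\Sigma'=k+O(\Phi),\qquad R*\Sigma'=O(\Phi).
\end{gather*}
These relations give \eqref{F0} and \eqref{F1}.\qed

\proofof{Lemma~\ref{lemstage}}
By the symmetry of the construction we can assume that $n$ is even. Gradients and lengths will be computed in the coordinates $(x,y,\vartheta)$, which changes only $K$ and a constant factor in \eqref{descent}. We write $f\lesssim g$ if $f\le n^Cg$ for large $n$. Since $s=2^{-n}$, any power of $s$ prevails over such factors, and $E_{n-2}\lesssim E_{n+2}$. We set $\hat F:=F/E_n$.

\step{Step 1: the shape of $\hat F$.}
We call
\[
 \cT:=\cB_n\cap\{S_{n-2}(x)\le s,\ \ S_{n-1}(y)\le s,\ \ S_n(x)\ge1-s\}
\]
the {\sl terrace}. It contains $\cI_n$. The points of $\cB_n\setminus(\cT\cup\cL_n)$ will be called {\sl cliff points}.

Since $JS_i'\le Cs_i^{-2}$ for all $i$, we have $k_\pm\lesssim E_ns^{-2}$ on $\cB_n$. At a cliff point, one of the numbers $S_{n-2}(x)$, $S_{n-1}(y)$, $S_n(x)$ lies in $[s/2,1-s]$. The derivative of that function is then at least $cs^{-3}$, and \eqref{F1} gives
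\begin{equation}\label{cliff}
 |\nabla\hat F|\gtrsim s^{-3}\qquad\text{at the cliff points}.
\end{equation}
On $\cT$ we have $\Phi_+=E_n(1+o(1))$ and $\Phi_-=o(E_n)$. So \eqref{F0} and \eqref{signs2} yield
\begin{equation}\label{slide}
 \hat F\le C,\qquad-C\le\de_\vartheta\hat F\le-c\qquad\text{on }\cT.
\end{equation}
Also, $k_\pm(r)\ge\Phi_\pm(r)/\sqrt{\pi r}$. By \eqref{signs2}, the definition of $\gamma_\pm$, and $\vartheta+\theta_{n+1}\ge n^{-2}$, we thus have on $\cT$
\begin{equation}\label{gate}
\begin{gathered}
 k_\pm\gtrsim E_ns^{-1/2},\qquad\beta_--\gamma_-\le-cn^{-2},\\
 \beta_+-\gamma_+=\alpha_0(\vartheta)(\vartheta-\theta_n)+O(s),\qquad c\le\alpha_0\le C.
\end{gathered}
\end{equation}

We call a point {\sl steep}\/ if $|\nabla\hat F|\ge s^{-1/4}$ there. Cliff points are steep. By \eqref{F1} and \eqref{gate}, a point of $\cT$ is steep in each of the following cases:
\begin{enumerate}
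\item[(a)] $y<2s$;
\item[(b)] $\vartheta\ge\theta_n+s^{1/5}$;
\item[(c)] $\vartheta\le\theta_n-s^{1/5}$ and $s+s^4\le x\le4s$.
\end{enumerate}
Indeed, $\Phi_-'(y)=0$ in case (a), $\Phi_+'(x)\ge0$ in case (b), and $\Phi_+'(x)=0$ in case (c). In each case one partial derivative of $\hat F$ has modulus $\gtrsim s^{-3/10}$.

Next, we define
\begin{gather*}
 \bar F(\vartheta):=\hat F(4s,2s,\vartheta),\qquad\Lambda:=\hat F-\bar F(\vartheta),\\
 \hat x:=(4s-x)^+/s,\qquad\hat y:=(2s-y)^+/s.
\end{gather*}
By \eqref{slide}, $-C\le\bar F'\le-c$. We claim that, on $\cT$,
\begin{equation}\label{excess}
 \big|\Lambda-s^{1/2}\big[\alpha_1(\theta_n-\vartheta)\hat x+\alpha_2\hat y\big]\big|\lesssim s,
\end{equation}
for some coefficients, depending on the point, with $1\lesssim\alpha_i\lesssim1$. To see this, we integrate \eqref{F1} along coordinate segments from $(4s,2s,\vartheta)$ to $(x,y,\vartheta)$. The terms $a_\pm\Phi_\pm'$ and $O(\Phi_++\Phi_-)$ contribute $\lesssim s$ to $\Lambda$, by the definition of $\cT$. The same is true of the whole segment when $x>4s$ or $y>2s$, since it then has length $O(s^4)$. What remains is evaluated by \eqref{gate} and by the bounds
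\[
 s^{1/2}\hat x\lesssim\frac1{E_n}\int_x^{4s}k_+\lesssim s^{1/2}\hat x\quad(x\le4s),\qquad
 s^{1/2}\hat y\lesssim\frac1{E_n}\int_y^{2s}k_-\lesssim s^{1/2}\hat y\quad(y\le2s).
\]
The lower bounds follow from \eqref{gate}. For the upper ones, note that $k_+$ on $[2s,4s]$ and $k_-$ on $[s,2s]$ are at most $CE_ns^{-1/2}$, and that $\int_0^{4s}k_+=J\Phi_+(4s)\le CE_ns^{1/2}$. This proves \eqref{excess}. In particular, $|\Lambda|\lesssim s^{1/2}$ on $\cT$, and $\Lambda(z(0))\le s^{3/5}$.

\step{Step 2: descent.}
By \eqref{cliff} and \eqref{slide}, $|\nabla\hat F|\ge c$ along the curve. So the error in \eqref{descent} is negligible with respect to $\nabla F$, and
\begin{equation}\label{angle}
 \frac d{dt}\hat F(z)\le-c\,|\nabla\hat F|\,|z'|,\qquad|z'|\ge cE_n.
\end{equation}
This is the angle condition used in \L ojasiewicz-type arguments, cf.~\cite{AMA}. Since $\hat F\ge0$ and $\hat F(z(0))\le C$, it gives $T\le C/E_n$. Together with \eqref{cliff}, it also shows that the total length covered at cliff points is at most $s^2$. Thus
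\begin{equation}\label{near}
 \text{$z(t)$ is within $s^2$ of the last point of $\cT$ visited up to time $t$.}
\end{equation}
Since $\bar F'$ is bounded, \eqref{angle} also implies
\begin{equation}\label{steep}
 \frac d{dt}\Lambda(z)\le-|z'|\qquad\text{at steep points}.
\end{equation}

\step{Step 3: bounds for $\vartheta$.}
The function $\hat F=\bar F(\vartheta)+\Lambda$ decreases along the curve, $\bar F'\le-c$, and $|\Lambda|\lesssim s^{1/2}$ on $\cT$. Using \eqref{near}, we deduce that
\begin{equation}\label{noback}
 \vartheta(t)\ge\vartheta(t')-s^{1/3}\qquad\text{for }t'\le t.
\end{equation}
We also have
\begin{equation}\label{noover}
 \vartheta(t)\le\theta_n+2s^{1/5}\qquad\forall\,t\in[0,T].
\end{equation}
Otherwise, some piece of the curve would cross the strip $s^{1/5}\le\vartheta-\theta_n\le2s^{1/5}$. By (b), all its points would be steep. By \eqref{steep}, $\Lambda$ would decrease by at least $s^{1/5}-s^2$ between the first and the last of its points in $\cT$. This contradicts $|\Lambda|\lesssim s^{1/2}$.

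\step{Step 4: waiting on the step.}
Let $T_1$ be the first time at which $\vartheta=\theta_n-s^{1/5}$, with $T_1:=T$ if there is no such time. Let $L(t)$ be the length of $z|_{[0,t]}$. As long as $t\le T_1$ and $x\ge s+s^4$, a point which is not steep lies in $\cT$ and, by (a) and (c), has $\hat x=\hat y=0$. At such a point $\Lambda\lesssim s$. Hence \eqref{steep} gives
\begin{equation}\label{phase1}
 \Lambda(z(t))\le\max\{s^{3/5}-L(t),\,s^{4/5}\}.
\end{equation}
Suppose that $x$ reaches $s+s^4$ at some time in $[0,T_1]$, and consider the last point of $\cT$ visited up to the first such time. There $\hat x\ge2$, by \eqref{near}, so \eqref{excess} yields
\[
 \Lambda\gtrsim s^{1/2}(\theta_n-\vartheta)\ge s^{7/10}.
\]
By \eqref{phase1}, this forces $L\le s^{3/5}$. But then $\theta_n-\vartheta\ge1$ and $\Lambda\gtrsim s^{1/2}$, which contradicts \eqref{phase1}. Therefore $x>s+s^4$ and \eqref{phase1} hold on the whole of $[0,T_1]$. In particular, $\cL_n$ is not reached in this interval.

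\step{Step 5: leaving the step.}
Assume $T_1<T$. Then $L(T_1)\ge1$, so $\Lambda(z(T_1))\le s^{4/5}$. By \eqref{noback} and \eqref{noover},
\begin{equation}\label{thr}
 |\vartheta-\theta_n|\le2s^{1/5}\qquad\text{on }[T_1,T].
\end{equation}
In this interval, a point which is not steep lies in $\cT$ and has $\hat y=0$. So $\Lambda\lesssim s^{7/10}$ there, by \eqref{excess}. Hence \eqref{steep} implies $\Lambda\le s^{2/3}$ on $[T_1,T]$.

\step{Step 6: conclusion.}
We have shown that $\Lambda\le s^{3/5}$ at all times, and that $\Lambda\le s^{2/3}$ as soon as $L\ge s^{3/5}$. From \eqref{excess}, \eqref{noover} and \eqref{near} we infer
\begin{equation}\label{ybound}
 \hat y\lesssim s^{1/10}\ \text{ at all times},\qquad\hat y\lesssim s^{1/6}\ \text{ when }L\ge1.
\end{equation}
So the face $y=s$ of $\cB_n$ is not reached. The face $x=s/2$ is not reached either, since \eqref{near} gives $x\ge s-s^2$. The two faces in the direction $\vartheta$ are excluded by \eqref{noback} and \eqref{noover}. On the remaining two faces, $\hat F\ge cE_{n-1}/E_n=cn$ by \eqref{F0}, whereas $\hat F\le C$ along the curve. Thus $z(T)$ is an interior point.

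Finally, let $z(T)\in\cL_n$. Then $T_1<T$, and at time $T$ we have \eqref{thr}, $x\ge s-s^2$ and $(2s-y)^+\lesssim s^{7/6}$. We also have $S_n(x)\le s/2$ and $S_{n-1}(y)\le s/2$. At the next stage, $(x,y,\vartheta,s)$ is replaced by $(y,x,-\vartheta,s/2)$. So these inequalities imply $z(T)\in\cI_{n+1}$.\qed

\proofof{Lemma~\ref{lemred}}
We work on an interval on which $v\in\cU$ and $Q(u)\le Z_0$, with $Z_0$ small, and write $m:=m(v)$.

\step{The fast component.}
By \eqref{defW},
\begin{equation}\label{zeta}
 \zeta:=(B-\lambda)q+\Pi\Psi'(u)=\Pi\big(w-\eps u_t-\phi'(u)\big).
\end{equation}
The function $\Psi$ is convex and vanishes on $[-r_0,r_0]$, while $|v|\le r_0/2$. Hence $\Psi'(u)q\ge\Psi(u)$ and $\Psi'(u)q\ge r_0|\Psi'(u)|/2$. Multiplying the definition of $\zeta$ by $q$, we obtain
\[
 \|q\|_V^2+Q(u)+\|\Psi'(u)\|_{L^1}\le C\|\zeta\|^2.
\]
We then multiply it by $Bq=Bu-\lambda v$ and use the standard inequality $(\Psi'(u),Bu)\ge0$. This gives
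\begin{equation}\label{coer}
 \|q\|_{H^2}^2+Q(u)+\|\Psi'(u)\|_{L^1}\le C\|\zeta\|^2.
\end{equation}
By Taylor's formula, $|\phi''(u)|$ is bounded both by $m+C|q|$ and by $m(1+|q|)+Cq^2$. Using the first bound for $\phi''(u)\nabla q$ and the second for $\phi''(u)\nabla v$, we get
\[
 \|\nabla\phi'(u)\|\le C\big(m+\|q\|_V\|q\|_{H^2}\big)\le C\big(m+Z_0^{1/2}\|\zeta\|\big).
\]
On the other hand, \eqref{zeta} implies $\|\zeta\|\le C(D^{1/2}+\|\nabla\phi'(u)\|)$. For small $Z_0$ it follows that
\begin{equation}\label{zeta2}
 \|\zeta\|^2\le C(D+m^2),\qquad\|\nabla\phi'(u)\|^2\le Cm^2+CZ_0D.
\end{equation}
The energy equality \eqref{energy} and the chain rule for $\io\phi(u)$ yield
\[
 \frac d{dt}Q(u)+D=-\langle u_t,\phi'(u)\rangle\le\frac14D+C\|\nabla\phi'(u)\|^2.
\]
We take $Z_0$ smaller if necessary and use \eqref{coer} and \eqref{zeta2}. For some $c_0>0$ we obtain $\frac d{dt}Q(u)+c_0Q(u)+\frac14D\le Cm^2$. Therefore the first inequality in \eqref{red1} holds for
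\[
 Z(t):=Q(u(t))+\frac14\int_0^te^{-c_0(t-\tau)}(D+m^2)(\tau)\,d\tau.
\]

\step{The slow component.}
For $\xi\in X$ we test $u_t+B_uw=0$ by $\cN_v\xi$:
\[
 \langle u_t,\cN_v\xi\rangle+(w,\xi)=\io\big(b(v)-b(u)\big)\nabla w\cdot\nabla\cN_v\xi.
\]
As $b(v)$ is Lipschitz in space, $\|\cN_v\xi\|_{H^2}\le C\|\xi\|$. So the right hand side is at most $C\|q\|_V\|\nabla w\|\|\xi\|$ in modulus. Moreover,
\[
 Pw=\eps v'+P\Psi'(u)+P\phi'(u),\qquad
 \|P\phi'(u)-\nabla F(v)\|\le C\big(m\|q\|+\|q\|^2\big).
\]
The operator $\eps\,\mathrm{Id}+P\cN_v$ is symmetric on $X$ and lies between two positive constants. Let $G(v)$ be its inverse. By \eqref{coer} and \eqref{zeta2}, we have shown that
\[
 \big\|v'+G(v)P\cN_vq_t+G(v)\nabla F(v)\big\|\le C(D+m^2).
\]
The map $v\mapsto G(v)P\cN_v$ is Lipschitz with values in the bounded operators from $V_0'$ to $X$, and $\|v'\|\le CD^{1/2}$. Hence $z_0:=v+G(v)P\cN_vq$ is absolutely continuous, and
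\[
 r:=z_0'+G(v)\nabla F(v)\qquad\text{satisfies}\qquad\|r\|\le C(D+m^2).
\]
We now define $z(t):=z_0(t)-\int_0^te^{-c_0(t-\tau)}r(\tau)\,d\tau$. The last integral has norm at most $CZ$. Thus
\[
 \|z-v\|\le CZ^{1/2},\qquad\|z'+G(v)\nabla F(v)\|\le CZ.
\]
Finally, $\|\nabla F(z)-\nabla F(v)\|\le C(m\|z-v\|+\|z-v\|^2)$ by Taylor's formula, and \eqref{red2} follows.\qed

\proofof{Theorem~\ref{main}}
We choose first $r_0$ and then $\nu$ so small that \eqref{close} holds. This fixes $W$ and $\Gamma$. Now let $b$ and $\eps$ be given, let $K$ be as in Lemma~\ref{lemred}, and let $N$ be a large even integer. We denote by $v_N$ the point of $\cU$ with coordinates
\[
 \big(4s_N-s_N^2,\ 2s_N-s_N^2,\ -\theta_{N-1}\big).
\]
The set $\cI_N$ contains a ball of radius $cs_N^2$ centered at $v_N$. We set
\[
 \cO:=\big\{u_0\in\cV_0:\ Q(u_0)<E_N^{3/2},\ \ \|Pu_0-v_N\|<E_N^{3/4}\big\}.
\]
This set is open and contains $v_N$. Let $u$ be any energy solution with datum in $\cO$. We construct times $0=t_N<t_{N+1}<\dots$ such that Lemma~\ref{lemred} applies on $[0,t_n]$ and
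\begin{equation}\label{induct}
 z(t_n)\in\cI_n,\qquad Z(t_n)\le E_n^{3/2}.
\end{equation}
For $n=N$ this follows from \eqref{red1}, because $E_N^{3/4}=o(s_N^2)$.

Assume \eqref{induct}. We follow the solution after $t_n$ as long as $v\in\cU$, $Z\le2E_n^{3/2}$ and $z\in\cB_n\setminus\cL_n$. During this time $\|z-v\|\le CE_n^{3/4}$. Hence $v$ stays in the interior of $\cU$ and $\rho_\pm(v)\le8s_n$, so that $m(v)\le E_n^{4/5}$ by \eqref{flat}. Then \eqref{red1} gives
\begin{equation}\label{Zdecay}
 Z(t)\le E_n^{3/2}e^{-c_0(t-t_n)}+CE_n^{8/5}<2E_n^{3/2},
\end{equation}
and \eqref{red2} implies \eqref{descent}. By Lemma~\ref{lemstage}, the curve $z$ cannot reach $\de\cB_n$, and it meets $\cL_n$ at a finite time $t_{n+1}$, with $z(t_{n+1})\in\cI_{n+1}$.

Between $t_n$ and $t_{n+1}$ the coordinate $\theta(z)$ changes by more than $1$, while $\|z'\|\le CE_n^{4/5}$. Thus $t_{n+1}-t_n\ge cE_n^{-4/5}$. By \eqref{Zdecay}, we conclude that $Z(t_{n+1})\le CE_n^{8/5}\le E_{n+1}^{3/2}$. This completes the induction, and also shows that $t_n\to\infty$.

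As $t\to\infty$, we have $Z\to0$. Hence $\|u-z\|_V\to0$ and $\io\Psi(u)\to0$. Moreover, $\rho_\pm(z)\to0$ and $|\theta(z)|\le1$. Thus $u(t)$ approaches $\Gamma$ in $\cV_0$. Finally, $\theta(z(t_n))$ tends to $-1$ along the even indices and to $1$ along the odd ones. By continuity, every point of $\Gamma$ is a limit point of $u$.\qed

\section{The semilinear heat equation}\label{secheat}

We keep the domain $\Omega$, the potential $W$ and the arc $\Gamma$ of Section~\ref{secmain}, and consider
\begin{equation}\label{heat}
 u_t=\Delta u+f(u)\ \text{ in }\Omega,\qquad\de_{\boldsymbol n}u=0\ \text{ on }\de\Omega,\qquad f:=-W'.
\end{equation}
For the first potential in \eqref{standard}, $f$ is a function of class $C^\infty(\RR)$ which is as close as we wish to $u-u^3$ in $C^2$, and coincides with it outside a small neighbourhood of $0$. Mass is no longer conserved, so the constants give an unstable direction. We deal with it by the Lyapunov-Perron method.

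\begin{theorem}\label{thmheat}
If $\nu$ is small enough, problem\/ \eqref{heat} has a bounded classical solution on $[0,\infty)$ whose $\omega$-limit set in $C(\overline\Omega)$ is the arc $\Gamma$.
\end{theorem}

\proofof{Theorem~\ref{thmheat}}
It suffices to find such a solution, with $|u|\le r_0$, of the equation
\begin{equation}\label{heat2}
 u_t+(B-\lambda)u=-\phi'(u).
\end{equation}
Let $P_-$ be the projection onto the constants, and $P_+:=\mathrm{Id}-P-P_-$. Choose $\sigma\in(0,\lambda/2)$ such that $e^{-t(B-\lambda)}P_+$ has norm at most $Ce^{-2\sigma t}$ on $C(\overline\Omega)$ for $t\ge0$. Let $\mathcal Y$ be the space of continuous functions $u:\RR\to C(\overline\Omega)$ for which the norm $\sup_te^{-\sigma|t|}\|u(t)\|_{L^\infty}$ is finite. Given $v_0\in X$, the solutions of \eqref{heat2} in $\mathcal Y$ with $Pu(0)=v_0$ are the fixed points of
\begin{multline*}
 (\mathcal Ku)(t):=v_0-\int_0^tP\phi'(u(\tau))\,d\tau
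 +\int_t^\infty e^{\lambda(t-\tau)}P_-\phi'(u(\tau))\,d\tau\\
 -\int_{-\infty}^te^{-(t-\tau)(B-\lambda)}P_+\phi'(u(\tau))\,d\tau.
\end{multline*}
The Lipschitz constant of $\mathcal K$ on $\mathcal Y$ is at most $C\|\phi''\|_{L^\infty}$, which is less than $1/2$ for small $\nu$. So there is a unique fixed point $u$, and it is smooth by parabolic regularity. Applying $\mathcal K$ to the constant function $v_0$, we find $\|\mathcal Kv_0-v_0\|_{\mathcal Y}\le Cm(v_0)$. Hence $\|u(0)-v_0\|_{L^\infty}\le Cm(v_0)$.

Every time translate of $u$ is again a solution in $\mathcal Y$. Therefore, with $v:=Pu$,
\begin{equation}\label{slave}
 \|u(t)-v(t)\|_{L^\infty}\le Cm(v(t))\qquad\forall\,t\in\RR.
\end{equation}
Since $v'=-P\phi'(u)$, Taylor's formula gives $\|v'+\nabla F(v)\|\le Cm(v)^2$. By \eqref{flat}, $v$ satisfies \eqref{descent} with $G=\mathrm{Id}$ whenever it lies in $\cB_n$ and $n$ is large.

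We take $v_0\in\cI_N$ with $N$ large, and apply Lemma~\ref{lemstage} for $n=N,N+1,\dots$ As in the proof of Theorem~\ref{main}, the curve $v$ passes through all the sets $\cI_n$ at times tending to infinity, and its $\omega$-limit set is $\Gamma$. By \eqref{slave} and \eqref{flat}, $|u|\le r_0$ for $t\ge0$, and $u-v\to0$ uniformly. This proves the theorem.\qed

\begin{remark}
For \eqref{heat}, the comparison principle implies that the solutions starting from an open and dense set of data converge \cite{Po1}. So the open set in Theorem~\ref{main} is a feature of the Cahn-Hilliard dynamics which has no analogue for \eqref{heat}. Our construction needs the extrema of the eigenfunctions to lie on the boundary, and thus does not cover Dirichlet conditions. We have not treated planar domains either.
\end{remark}

\end{document}
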